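# The dynamical Alekseevskii conjecture, with and without torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homogeneous Ricci flow is immortal if and only if its universal cover is diffeomorphic to $\mathbb R^n$. This is the dynamical Alekseevskii conjecture. More generally, a homogeneous generalized Ricci flow keeps nonpositive generalized scalar curvature if and only if its universal cover is diffeomorphic to $\mathbb R^n$. We also show that every simply connected homogeneous expanding generalized Ricci soliton is diffeomorphic to $\mathbb R^n$, is algebraic, and has harmonic torsion.

## 1. Introduction

The generalized Ricci flow of a metric $g$ and a closed three-form $H$ on a connected manifold $M^n$ is
$$\partial_tg=-2\operatorname{Ric}+\tfrac12H^2,\qquad \partial_tH=-dd^*H,\qquad H^2(X,X)=|\iota_XH|^2 .$$
All norms are full contractions. For $H=0$ this is the Ricci flow. A solution is *homogeneous* if it is invariant under a transitive Lie group, and the flow is then an ODE. The *generalized scalar curvature* is $S=\operatorname{scal}-\frac1{12}|H|^2$.

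**Theorem A.** *A homogeneous Ricci flow on $M^n$ is immortal if and only if the universal cover of $M$ is diffeomorphic to $\mathbb R^n$.*

With torsion, immortality is not the right condition, since the round $S^3$ with its Cartan three-form is a fixed point. The following statement contains Theorem A.

**Theorem B.** *For a homogeneous generalized Ricci flow with maximal interval $[0,T)$, the following are equivalent:*

1. *$S(t)\le0$ for all $t\in[0,T)$;*
2. *the universal cover of $M$ is diffeomorphic to $\mathbb R^n$.*

*In this case $T=\infty$ and $|\mathrm{Rm}|+|H|^2\le C/t$.*

An *expanding soliton* is a solution $(g_t,H_t)=t\,\psi_t^*(g,H)$, $t>0$, where the $\psi_t$ are diffeomorphisms with $\psi_{st}=\psi_s\psi_t$. This normalizes the soliton constant to $\lambda=-\frac12$. For an endomorphism $A$ and a form $\omega$, write $A\cdot\omega=\omega(A\,\cdot,\dots,\cdot)+\dots+\omega(\cdot,\dots,A\,\cdot)$.

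**Theorem C.** *Let $(M,g,H)$ be a simply connected homogeneous expanding soliton, and let $\mathfrak g$ be the Lie algebra of its full symmetry group. Then $M$ is diffeomorphic to $\mathbb R^n$. There is a derivation $D$ of $\mathfrak g$, zero on the isotropy algebra and symmetric on the tangent space, such that*
$$g^{-1}\big(\operatorname{Ric}-\tfrac14H^2\big)=\lambda\operatorname{Id}+D,\qquad d^*H=0,\qquad D\cdot H=-2\lambda H .$$

**Corollary D.** *(a) The Ricci flow of a closed locally homogeneous manifold is immortal if and only if the manifold is aspherical.*

*(b) On a connected homogeneous space $G/K$ with $K$ compact, the space of $G$-invariant metrics of positive scalar curvature is empty or contractible.*

### Previous results

Lafuente [Laf] proved the "if" part of Theorem A. The converse was posed by Böhm and Lafuente in [BL18], where they showed that blow-downs of immortal homogeneous Ricci flows subconverge to expanding solitons. It was known in these cases:

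- compact spaces [Bö];
- isometry groups with a compact normal semisimple subgroup, and dimensions at most four [Ar1];
- two special families of metrics [Ar2, Ar3];
- dimension five [D5];
- Einstein metrics, by Böhm and Lafuente's solution of the Alekseevskii conjecture [BL23].

We use the last result in our proof.

With torsion, Fusi, Lafuente and Stanfield proved immortality on Lie groups diffeomorphic to $\mathbb R^n$ [FLS1]. They proved subconvergence to solitons on groups with positive semidefinite Killing form [FLS2]. Cortés, Dwivedi and Jetter [CDJ] asked whether the algebraic soliton equations capture all left-invariant self-similar solutions, and proved this for nilpotent groups. Theorem C extends their theorem to all homogeneous expanding solitons, with respect to the full symmetry group. Chen, Chen and Zhu [CCZ] obtained harmonicity and structure results for solitons on Lie groups that are assumed to be algebraic. For $H=0$, Theorem C follows from [Jab, LL, BL23].

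### Method

Blow-downs may collapse, so their limits do not directly determine the topology of $M$. Our main new tool is a quantity that survives collapse. If $M$ is simply connected but not Euclidean, some compact semisimple group has homotopically nontrivial orbit maps in $M$. The least energy of these maps, measured in $g(t)/t$, is bounded below. We show in §3 that it nevertheless decays at a definite rate whenever the flow is close to a contractible limit of soliton type.

Sections 4 and 5 produce these limits. They combine Poincaré recurrence with a version of the Lyapunov function of [BL18]. Invariant theory is applied on the double of the nilradical, as was done for algebraic solitons in [CCZ].

### Results used

Besides standard Lie theory and the Kirwan–Ness theorem (stated in §4), we use the following.

- **(R1)** A connected homogeneous Einstein manifold with negative scalar curvature is diffeomorphic to Euclidean space [BL23].
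- **(R2)** Homogeneous Riemannian manifolds satisfy $|\mathrm{Rm}|\le C(n)|\operatorname{Ric}|$ [BLS].
- **(R3)** A homogeneous metric on $\mathbb R^n$ has $\operatorname{scal}\le0$ [BB].
- **(R4)** Along a homogeneous flow, $S'=2|\operatorname{Ric}-\frac14H^2|^2+\frac12|d^*H|^2$ [Str, FLS1].
- **(R5)** A bound for $|\mathrm{Rm}|+|H|^2$ on a time interval gives scale-invariant bounds for all covariant derivatives of $\mathrm{Rm}$ and $H$ away from its initial time. These are the Shi-type estimates [GS, Ch. 5]. Their maximum principle proof applies to homogeneous flows because all norms are constant in space.

## 2. Blow-downs

**Lemma 2.1.** *If $S\le0$ on $[0,T)$, then $T=\infty$, and for all $j\ge0$,*
$$t^{1+j/2}|\nabla^j\mathrm{Rm}|+t^{(1+j)/2}|\nabla^jH|\le C_j .$$

*Proof.* The trace of $\operatorname{Ric}-\frac14H^2$ is $S-\frac16|H|^2$. Hence
$$|S|+\tfrac16|H|^2\le\sqrt n\,|\operatorname{Ric}-\tfrac14H^2|.$$
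By (R4), $S'\ge\frac2nS^2$, so $S\ge-n/2t$. Put $\kappa=|\mathrm{Rm}|+|H|^2$. By (R2) and (R4), $\kappa^2\le CS'$, and therefore $\int_{t/2}^t\kappa^2\le C/t$.

For $T'<T$, let $t_0$ maximize $t\kappa(t)$ on $[0,T']$. Put $\Lambda=\kappa(t_0)$ and suppose $t_0\Lambda\ge1$. On $[t_0/2,t_0]$ we have $\kappa\le2\Lambda$. By (R5), $|\kappa'|\le C\Lambda^2$ on $[t_0-\frac1{4\Lambda},t_0]$. So $\kappa\ge\Lambda/2$ on a subinterval of length $c/\Lambda$, and the integral bound gives $t_0\Lambda\le C$.

Thus $t\kappa\le C$ on $[0,T)$. The ODE cannot leave a compact set in finite time, so $T=\infty$. The remaining bounds follow from (R5). ∎

Assume from now on that $S\le0$ and that $M$ is simply connected. Let $G$ be the identity component of the symmetry group of the flow, and fix $p\in M$. For $\tau>0$, the *$\tau$-rescaling* of a flow is $\tau^{-1}(g,H)(\tau t)$.

Let $\Omega\subset\mathbb R^n$ be the ball of small radius $r$ about $0$. For $s\ge0$, let $\pi_s:\Omega\to M$ be the exponential map of $e^{-s}g(e^s)$ at $p$, in an orthonormal frame depending continuously on $s$. By Lemma 2.1 we can choose $r$ so that every $\pi_s$ is a local diffeomorphism. Let $z_s$ be the pullback by $\pi_s$ of the $e^s$-rescaling. By Lemma 2.1 and Arzelà–Ascoli,
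$$\mathcal Z=\overline{\{z_s:s\ge0\}}\subset C^\infty_{\rm loc}(\Omega\times(0,\infty))$$
is a compact metrizable space of solutions.

If $\gamma\in G$ and $\gamma p=\pi_s(v)$, then $\gamma$ lifts to a local symmetry of $z_s$. The lift sends $0$ to $v$ and is defined on the ball of radius $r-|v|$. Such lifts subconverge smoothly, so every $w\in\mathcal Z$ is locally homogeneous.

The symmetries of $w$ near the identity form a closed subgroup of the local isometry group of its time-one metric. Hence the Lie algebra $\mathfrak g(w)$ of vector fields preserving $w$ is transitive. The time slices of $w$ are real analytic, and germs of such vector fields extend to $\Omega$ [Nom].

**Definition.** An element $w=(g,H)\in\mathcal Z$, with $\mathfrak g=\mathfrak g(w)$, is a *model* if the following hold.

- **(M1)** The germ of $w$ at $0$ is the germ, at a point $o$, of a flow on a contractible manifold $\Sigma$ on which a connected group with Lie algebra $\mathfrak g$ acts transitively by symmetries.
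- **(M2)** There is $U\in T_o\Sigma$ such that the quadratic form
$$q(Y)=(g-\partial_tg)(Y,Y)-U(|Y|^2),\qquad Y\in\mathfrak g,$$
evaluated at $o$ and $t=1$, is positive semidefinite. Its kernel $\mathfrak u$ is a subalgebra that acts completely reducibly on $\mathfrak g$. For $Y\in\mathfrak u$, we have $\iota_YH=0$ at $o$ and $t=1$.

**Proposition 2.2.** *There are $T_k\to\infty$ such that the measures $\frac1{T_k}\int_0^{T_k}\delta_{z_s}\,ds$ converge weakly to a probability measure $\nu$ on $\mathcal Z$, and $\nu$-almost every $w$ is a model.*

We prove this in §§4–5, independently of §3.

## 3. The energy of compact orbits

Suppose that $M$ is not diffeomorphic to $\mathbb R^n$. We derive a contradiction from Proposition 2.2.

Let $K'$ be a maximal compact subgroup of $G$ containing the isotropy group $G_p$. Since $G/K'$ is diffeomorphic to Euclidean space, the orbit $K'p$ has positive dimension, and its inclusion in $M$ is a homotopy equivalence. In particular $K'p$ is simply connected, so the semisimple part of $K'$ acts transitively on it. Let $L$ be the universal cover of this semisimple part. It is compact.

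The orbit map $L\to M$, $l\mapsto lp$, is not null-homotopic. Otherwise, homotopy lifting for the bundle $L\to K'p$ would deform $\operatorname{id}_L$ into a single fibre, although $\operatorname{id}_L$ has degree one.

Let $\mathfrak g_M$ and $\mathfrak l$ be the Lie algebras of $G$ and $L$. Let $\mathcal O\subset\operatorname{Hom}(\mathfrak l,\mathfrak g_M)$ be the $\operatorname{Ad}(G)$-orbit of the inclusion. Fix a basis $X_i$ of $\mathfrak l$, view elements of $\mathfrak g_M$ as vector fields, and set
$$E(s)=\inf_{\rho\in\mathcal O}\ \sum_i|\rho X_i|^2_{e^{-s}g(e^s)}(p).$$

**Lemma 3.1.** *The infimum is attained, $\log E$ is Lipschitz, and $E\ge c>0$.*

*Proof.* By Whitehead's lemma and [NR], every $\operatorname{Ad}(G)$-orbit of Lie algebra homomorphisms $\mathfrak l\to\mathfrak g_M$ is open. Hence every orbit is closed.

The Killing form $B$ of $\mathfrak g_M$ is negative definite on the isotropy algebra, and $B(\rho X_i,\rho X_i)$ is constant on $\mathcal O$. So a bound on $(\rho X_i)(p)$ gives a bound on $\rho X_i$. Thus the infimum is attained. The Lipschitz bound follows from Lemma 2.1.

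Give $L$ the left-invariant metric in which the $X_i$ are orthonormal. The orbit map of a minimizing $\rho$ is $\sqrt{E(s)}$-Lipschitz into $(M,e^{-s}g(e^s))$. It is homotopic to the original orbit map, since $G$ is connected.

Since $L$ is compact and simply connected, there is $\ell>0$ with the following property. Any two paths with the same endpoints and length at most $\operatorname{diam}L+1$ are homotopic through paths of length at most $\ell$. Paths from $p$ of length less than $r$, and homotopies of such paths, lift through $\pi_s$. If $\ell\sqrt{E(s)}<r$, the orbit map therefore lifts to $\Omega$ and is null-homotopic. Hence $E\ge r^2/\ell^2$. ∎

Suppose $E$ is differentiable at $s$ and $\rho$ is a minimizer there. Comparing $E$ with the energy of this fixed $\rho$ gives
$$(\log E)'(s)=-\frac1{E(s)}\sum_i(g-\partial_tg)(\rho X_i,\rho X_i).\tag{1}$$
The right side is computed in $z_s$, at the origin and $t=1$.

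**Lemma 3.2.** *For every model $w$ there are a neighbourhood $\mathcal N\subset\mathcal Z$ of $w$ and $\delta>0$ such that $(\log E)'(s)\le-\delta$ whenever $z_s\in\mathcal N$ and the derivative exists.*

*Proof.* Otherwise there are $s_k$ with $z_{s_k}\to w$ and $\liminf(\log E)'(s_k)\ge0$. Put $E_k=E(s_k)$ and choose minimizers $\rho_k$. All limits below are taken along one fixed nonprincipal ultrafilter, and all norms are taken at $t=1$.

Pull $\mathfrak g_M$ back to $\Omega$ by $\pi_{s_k}$, and give it the norm $\|Y\|=|Y(0)|+|\nabla Y(0)|$. Sequences that are bounded in these norms converge smoothly, by the Killing equation. Their limits form a subalgebra $\mathfrak a\subset\mathfrak g=\mathfrak g(w)$ of dimension $\dim G$. We regard $\mathfrak g$ as an algebra of vector fields on $\Sigma$. The subalgebra $\mathfrak a$ need not be transitive.

*Step 1: the normalizer $\mathfrak b$ of $\mathfrak a$ in $\mathfrak g$ is transitive.* Consider limits of lifts of elements $\gamma_k\in G$ that send $0$ to a fixed point $v$ near $0$. These limits are local symmetries of $w$ that preserve $\mathfrak a$. They extend to global symmetries of $\Sigma$, because $\Sigma$ is complete, simply connected and analytic.

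Let $\Gamma$ be the semigroup they generate. The images of $o$ under the generators fill a ball about $o$, so $\Gamma o=\Sigma$. The closed group of symmetries preserving $\mathfrak a$ contains $\Gamma$ and has Lie algebra $\mathfrak b$. This proves Step 1.

We will use the following observation twice.

$(*)$ *If $X\in\mathfrak l$, $N_k\to\infty$ and $\rho_kX/N_k\to Y$, then $\operatorname{ad}Y$ is nilpotent on $\mathfrak b$.*

Indeed, the eigenvalues of $\operatorname{ad}(\rho_kX)$ on $\mathfrak g_M$ do not depend on $k$. So $\operatorname{ad}Y$ is nilpotent on $\mathfrak a$. It also maps $\mathfrak b$ into $\mathfrak a$.

*Step 2: the limits $Y_i=\lim\rho_kX_i/\sqrt{E_k}$ exist.* Put $N_k=\max_i\|\rho_kX_i\|$, and suppose $N_k/\sqrt{E_k}\to\infty$. Then $N_k\to\infty$ by Lemma 3.1. For some $i$, the limit $Y=\lim\rho_kX_i/N_k$ is nonzero and vanishes at $o$. Its linearization on $T_o\Sigma$ is skew-symmetric. By $(*)$ and Step 1 it is also nilpotent, so it is zero. Hence $Y=0$, a contradiction.

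*Step 3: the function $f=\sum_i|Y_i|^2$ satisfies $f\ge f(o)=1$ on all of $\Sigma$.* For $\psi\in\Gamma$, the fields $\psi^*Y_i$ are limits of $\rho_k'X_i/\sqrt{E_k}$, where $\rho_k'\in\mathcal O$ is a conjugate of $\rho_k$. This is clear for a generator and follows for products by induction. By the definition of $E_k$,
$$f(\psi o)=\sum_i|\psi^*Y_i|^2(o)\ge1 .$$

*Step 4: $E_k\to\infty$.* Otherwise the $\rho_k$ converge to a homomorphism $\mathfrak l\to\mathfrak g$, which integrates to an isometric action of $L$ on $\Sigma$. Since $\Sigma$ is contractible, its isotropy groups are maximal compact subgroups of its connected isometry group. So $L$ has a fixed point. There $f=0$, contradicting Step 3.

It follows that
$$[Y_i,Y_j]=\lim\rho_k[X_i,X_j]/E_k=0.$$
By $(*)$, each $\operatorname{ad}Y_i$ is nilpotent on $\mathfrak b$.

*Step 5: conclusion.* By Step 3, $U(f)=0$. So (1) gives
$$0\le\lim(\log E)'(s_k)=-\sum_iq(Y_i).$$
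By (M2), every $Y_i$ lies in $\mathfrak u$.

Since $\mathfrak u$ acts completely reducibly on $\mathfrak g$, it is reductive and its centre acts semisimply. We can therefore write $Y_i=Y_i^s+Y_i^n$, with $Y_i^s\in\mathfrak u$ and $Y_i^n\in[\mathfrak u,\mathfrak u]$ inducing the Jordan decomposition of $\operatorname{ad}Y_i$ on $\mathfrak g$.

Jordan decomposition restricts to invariant subspaces, so $[Y_i^s,\mathfrak b]=0$. By Step 1, the Killing field $Y_i^s$ has constant length. Bochner's formula gives $\operatorname{Ric}(Y_i^s,Y_i^s)=|\nabla Y_i^s|^2$. Since $\iota_{Y_i^s}H=0$ at $o$,
$$0=q(Y_i^s)=|Y_i^s|^2+2|\nabla Y_i^s|^2 .$$
Thus $Y_i^s=0$.

The $Y_i$ are now commuting nilpotent elements of the real semisimple algebra $[\mathfrak u,\mathfrak u]$. They lie in the nilradical of a parabolic subalgebra [BT]. Hence there is $A\in[\mathfrak u,\mathfrak u]$ with $\operatorname{Ad}(\exp\sigma A)Y_i\to0$ for all $i$ as $\sigma\to\infty$. Then $f(\exp(-\sigma A)o)\to0$, contradicting Step 3. ∎

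**Proof of Theorem B.** The implication (2)⇒(1) is (R3), and the last assertion is Lemma 2.1.

Assume (1), pass to the universal cover, and suppose (2) fails. Let $O_\delta$ be the union of all open sets $\mathcal N\subset\mathcal Z$ for which the conclusion of Lemma 3.2 holds with constant $\delta$. Put $O=\bigcup_{\delta>0}O_\delta$. By Proposition 2.2, $\nu(O)=1$, so $\nu(O_\delta)\ge\frac12$ for some $\delta>0$.

These sets are open. Hence the proportion of $s\in[0,T_k]$ with $z_s\in O$ tends to $1$, and the proportion with $z_s\in O_\delta$ has lower limit at least $\frac12$. The derivative $(\log E)'$ is bounded, is negative when $z_s\in O$, and is at most $-\delta$ when $z_s\in O_\delta$. Therefore
$$\limsup_k\frac{\log E(T_k)}{T_k}\le-\frac\delta2 .$$
This contradicts $E\ge c$. ∎

**Proof of Theorem A.** For $H=0$ we have $\operatorname{scal}'\ge\frac2n\operatorname{scal}^2$. So an immortal solution has $\operatorname{scal}\le0$ at all times. Apply Theorem B. ∎

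**Proof of Corollary D.** (a) The universal cover is homogeneous, and a contractible homogeneous Riemannian manifold is diffeomorphic to $\mathbb R^n$. Apply Theorem A.

(b) If the space is nonempty, the universal cover is not Euclidean, by (R3). By Theorem A every invariant flow becomes extinct in finite time. Its scalar curvature increases strictly, by (R2) and (R4), and tends to $+\infty$ [Laf]. So the first time at which $\operatorname{scal}\ge1$ depends continuously on the initial metric.

Flowing up to that time deforms the convex set of all invariant metrics into the subset $\{\operatorname{scal}>0\}$, and preserves this subset throughout. The inclusion is therefore a homotopy equivalence. ∎

## 4. A monotone quantity

### 4.1. Invariant theory

Let $W$ be a vector space with a symmetric form $(\,,)$ of split signature. An inner product $\mathcal G$ is *compatible* if $\mathcal G=(J\cdot,\cdot)$ with $J^2=1$. Let $\mathfrak p$ be the space of $\mathcal G$-symmetric elements of $\mathfrak o(W)$, with $\langle A,A'\rangle=\frac12\operatorname{tr}AA'$. The spectrum of an element of $\mathfrak p$ is symmetric about $0$.

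The moment map $\mathsf m(\varphi)\in\mathfrak p$ of a three-form $\varphi$ is defined by
$$\langle\mathsf m(\varphi),A\rangle=-\tfrac1{12}\langle A\cdot\varphi,\varphi\rangle\qquad(A\in\mathfrak p).$$
If $\theta\in\mathfrak o(W)$ and $\theta\cdot\varphi=0$, then
$$\langle\mathsf m(\varphi),[\theta,\theta^t]\rangle=\tfrac1{12}|\theta^t\cdot\varphi|^2.\tag2$$

We use the real Kirwan–Ness theorem [HSS, BL20] in the following form. Fix a compatible $\mathcal G_0$, and suppose $\varphi\ne0$ has $0$ in the closure of its $\mathrm O(W)$-orbit. Then there is $0\ne\beta\in\mathfrak p$ with these properties.

- The form $\varphi$ is a sum of eigenvectors of the operator $\beta\,\cdot$ with eigenvalues $\le-1$. Let $\varphi_0$ be its component of eigenvalue $-1$.
- The orbit $G'_\beta\varphi_0$ is bounded away from $0$. Here the centralizer of $\beta$ is $\exp(\mathbb R\beta)\times G'_\beta$, and the Lie algebra of $G_\beta'$ is trace-orthogonal to $\beta$.
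- The stabilizer of $\varphi$ lies in the parabolic subgroup $Q_\beta$. This is the subgroup preserving, for each $a$, the sum of the eigenspaces of $\beta$ with eigenvalues $\ge a$.

We write $a_x$ for the eigenvalue of an eigenvector $x$.

**Lemma 4.1.** *Let $\varphi(x,y,z)=([x,y],z)$ be a three-form defined by a nilpotent Lie bracket on $W$. To each compatible $\mathcal G$ one can assign, smoothly, an element $\beta\in\mathfrak p$ whose eigenvalues lie in $(-1,1)$ and do not depend on $\mathcal G$, such that:*

*(a) if $\varphi(x,y,z)\ne0$, then $a_x+a_y+a_z\le-1$;*

*(b) if $\theta\in\mathfrak o(W)$, $\theta\cdot\varphi=0$ and $(\theta x,y)\ne0$, then $a_x+a_y\le0$;*

*(c) if $\partial_t\mathcal G_t=-2\mathcal G_t(R_t\cdot,\cdot)$ and $\tau|\varphi|^2_{\mathcal G_\tau}$ is bounded along a sequence $\tau\to\infty$, then along that sequence*
$$2\int_1^\tau\langle R_t,\beta\rangle\,dt\ge|\beta|^2\log\tau-C .$$

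*Proof.* If $\varphi=0$, take $\beta=0$. Otherwise fix $\mathcal G_0$.

Every nonzero $\varphi'$ in the closure of $\mathbb R_+\mathrm O(W)\varphi$ defines a nilpotent Lie bracket. An inner derivation $\theta$ of it maps each term of the lower central series into the next. So $\theta$ is trace-orthogonal to all derivations, and $\theta^t$ is a derivation only if $\theta=0$. By (2),
$$\langle\mathsf m(\varphi'),[\theta,\theta^t]\rangle>0\quad\text{for every inner derivation }\theta\ne0 .\tag3$$
In particular $\mathsf m(\varphi')\ne0$. The moment map vanishes at a point of least norm in the orbit closure of $\varphi$, so that point is $0$. Thus the Kirwan–Ness theorem provides $\beta$.

Every compatible inner product is $\mathcal G_0(h\cdot,h\cdot)$ for some $h\in Q_\beta$. Assign to it $h^{-1}\beta h$, which does not depend on the choice of $h$. Then (a) and (b) hold.

For (c), write $h=\exp(\alpha\beta)h'u$, with $h'\in G_\beta'$ and $u$ in the unipotent radical. Projection onto the eigenvalue $-1$ component gives
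$$|\varphi|_{\mathcal G}\ge e^\alpha|h'\varphi_0|_{\mathcal G_0}\ge ce^\alpha.$$
Along a path, $\langle R_t,\beta\rangle=-\alpha'|\beta|^2$. These two facts give (c).

It remains to bound the eigenvalues, for which we adapt an argument of Heber [Heb]. Let $\varphi'$ have least norm in the closure of $G'_\beta\varphi_0$. Then $\beta\cdot\varphi'=-\varphi'$, so $1+\beta$ is a derivation of the bracket of $\varphi'$. The element $\mathsf m(\varphi')$ commutes with $\beta$ and is orthogonal to the Lie algebra of $G'_\beta$. Hence it is a positive multiple of $\beta$.

Let $x$ be an eigenvector of $\beta$ and let $\theta=\operatorname{ad}x$ for this bracket. Then
$$\operatorname{tr}(\beta[\theta,\theta^t])=(1+a_x)\operatorname{tr}\theta\theta^t.$$
If $\theta\ne0$, then (3) gives $a_x>-1$. If $\theta=0$, let $A\in\mathfrak p$ be the orthogonal projection onto $\mathbb Rx$ minus that onto $\mathbb RJx$. Since $\iota_x\varphi'=0$, we have $\langle\mathsf m(\varphi'),A\rangle\ge0$, so $a_x\ge0$. Symmetry of the spectrum finishes the proof. ∎

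### 4.2. The flow on the double

Fix $w=(g,H)\in\mathcal Z$. Let $\mathfrak g=\mathfrak g(w)$ have isotropy algebra $\mathfrak k$, Killing form $B$ and nilradical $\mathfrak n$. The $B$-orthogonal complement $\mathfrak m$ of $\mathfrak k$ is identified with the tangent space. It contains $\mathfrak n$, because $B(\mathfrak n,\cdot)=0$. Write $\mathfrak m=\mathfrak r\oplus\mathfrak n$, orthogonally with respect to $g(t)$.

Let $\mu=[\,,]_{\mathfrak m}$, and define $U\in\mathfrak r$ by $g(U,X)=\operatorname{tr}\operatorname{ad}X$. This vector is fixed by $\mathfrak k$, so it defines an invariant vector field. By [Bes, 7.38],
$$\operatorname{Ric}=\operatorname{Ric}^*-\operatorname{Sym}(\operatorname{ad}U)=\operatorname{Ric}^*+\tfrac12\mathcal L_Ug,$$
where, for an orthonormal basis $e_i$ of $\mathfrak m$,
$$\operatorname{Ric}^*(X,X)=-\tfrac12\sum_i|\mu(X,e_i)|^2+\tfrac14\sum_{i,j}g(\mu(e_i,e_j),X)^2-\tfrac12B(X,X).\tag4$$
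Put
$$P=\operatorname{Ric}^*-\tfrac14H^2,\qquad \eta=d^*H-\iota_UH,\qquad S^*=\operatorname{tr}\operatorname{Ric}^*-\tfrac1{12}|H|^2 .$$
The form $\eta$ is the algebraic codifferential of $H$. That is, $\langle db,H\rangle=3\langle b,\eta\rangle$ for $b\in\Lambda^2\mathfrak m^*$, where $d$ is defined using $\mu$.

Pull the flow back by the automorphisms of $(\mathfrak g,\mathfrak k)$ generated by $-\operatorname{ad}U(t)$, starting from the identity at $t=1$. It becomes
$$\partial_tg=-2P,\qquad H=H(1)+db,\qquad\partial_tb=-\eta,\qquad b(1)=0 .\tag5$$
We work with this gauged flow unless stated otherwise.

Give $\mathbb W=\mathfrak m\oplus\mathfrak m^*$ the split form $(X+\xi,Y+\zeta)=\xi(Y)+\zeta(X)$ and the inner product $g\oplus g^{-1}$. Define a three-form $\Phi$ on $\mathbb W$ by
$$\Phi(X,Y,Z)=H(X,Y,Z),\qquad\Phi(X,Y,\xi)=\xi(\mu(X,Y)),$$
and let $\Phi$ vanish when two arguments are covectors.

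For a two-form $b$, let $A_b\in\mathfrak o(\mathbb W)$ send $X+\xi$ to $\iota_Xb$. Then $A_b\cdot\Phi=db$. Pairing with the block-diagonal elements of $\mathfrak p$ and with the elements $A_b+A_b^t$ gives the following formulas (compare [FLS2]):
$$\mathcal R:=\operatorname{diag}(P,-P)-\tfrac12(A_\eta+A_\eta^t)=\mathsf m(\Phi)-\tfrac12\operatorname{diag}(B,-B),\tag6$$
$$S^*=-\tfrac1{12}|\Phi|^2-\tfrac12\operatorname{tr}_gB .$$
Differentiating along (5), we get
$$(S^*)'=2|P|^2+\tfrac12|\eta|^2=2|\mathcal R|^2 .\tag7$$

Write $\mathbb W=\mathfrak r\oplus W\oplus\mathfrak r^*$ with $W=\mathfrak n\oplus\mathfrak n^*$, and put $\varphi=\Phi|_W$.

Since $dH=0$, the $H$-twisted Dorfman bracket makes $\mathfrak g\oplus\mathfrak g^*$ a Lie algebra. The space $W$ is the quotient of the ideal $\mathfrak n\oplus\mathfrak g^*$ by the ideal $\operatorname{ann}(\mathfrak n)$. It is a nilpotent Lie algebra with three-form $\varphi$. Each $X\in\mathfrak r$ acts on it by an operator $\theta_X\in\mathfrak o(W)$ with
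$$(\theta_Xx,y)=\Phi(X,x,y),\qquad\theta_X\cdot\varphi=0 .$$

The map $\exp A_{b(t)|_{\mathfrak n}}$ identifies $(W,\varphi(t),g\oplus g^{-1})$ with $(W,\varphi(1),\mathcal G_t)$ for a path of compatible inner products $\mathcal G_t$. Under this identification, (5) gives $\partial_t\mathcal G_t=-2\mathcal G_t(\mathcal R_W\cdot,\cdot)$, where $\mathcal R_W$ is the $W$-block of $\mathcal R$.

Apply Lemma 4.1 to $(W,\varphi(1),\mathcal G_t)$ and transport the result back to obtain $\beta(t)$. Set
$$\hat\beta=(-\operatorname{Id}_{\mathfrak r})\oplus\beta\oplus\operatorname{Id}_{\mathfrak r^*},\qquad|\hat\beta|^2=\dim\mathfrak r+|\beta|^2 .$$

**Lemma 4.2.** *The quantity $\Delta=\langle\mathcal R,\hat\beta\rangle+S^*$ is nonnegative, and the function*
$$\mathcal F(t)=2tS^*-2\int_1^t\langle\mathcal R,\hat\beta\rangle+|\hat\beta|^2\log t$$
*satisfies*
$$t\mathcal F'=|2t\mathcal R-\hat\beta|^2+2t\Delta\ge0 .\tag8$$

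*Proof.* Since $B(\mathfrak n,\cdot)=0$, the Killing form terms in $\Delta$ cancel. In an orthonormal eigenbasis of $\hat\beta$ adapted to the splitting,
$$\Delta=\tfrac1{12}\sum_{x,y,z}(-1-a_x-a_y-a_z)\,\Phi(x,y,z)^2 .\tag9$$
Every term is nonnegative:

- For type $(W,W,W)$, use Lemma 4.1(a).
- For type $(\mathfrak r,W,W)$, use Lemma 4.1(b).
- For types $(\mathfrak r,\mathfrak r,W)$ and $(\mathfrak r,\mathfrak r,\mathfrak r)$, the coefficient is strictly positive.
- Since $\mathfrak n$ is an ideal, the only nonzero components involving $\mathfrak r^*$ have type $(\mathfrak r,\mathfrak r,\mathfrak r^*)$. Their coefficient is zero.

Equation (8) follows from (7) by expanding the square. ∎

## 5. Recurrent flows are models

Call $w\in\mathcal Z$ *recurrent* if there are $\tau_l\to\infty$ and $w_l\to w$ in $\mathcal Z$ such that the germ of $w_l$ at $0$ is isomorphic to that of the $\tau_l$-rescaling of $w$.

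Consider the averages over $s\in[0,T]$ of the point masses at $(z_s,z_{s+1},\dots)\in\mathcal Z^{\mathbb N}$. Along some sequence $T_k\to\infty$ they converge to a shift-invariant probability measure. Let $\nu$ be its first marginal.

Every sequence $(w_0,w_1,\dots)$ in the support is a limit of sequences $(z_s,z_{s+1},\dots)$. So the germ of $w_j$ is isomorphic to that of the $e^j$-rescaling of $w_0$. By Poincaré recurrence, $\nu$-almost every $w$ is recurrent. Proposition 2.2 therefore follows from the next three lemmas.

**Lemma 5.1.** *If $w$ is recurrent, then at $t=1$ there is a symmetric $\beta\in\mathfrak o(W)$, with eigenvalues in $(-1,1)$, whose extension $\hat\beta$ satisfies*
$$2\mathcal R=\hat\beta,\qquad\hat\beta\cdot\Phi=-\Phi .\tag{10}$$

*Proof.* Limits of elements of $\mathfrak g(w_l)$ lie in $\mathfrak g=\mathfrak g(w)$. Each $\mathfrak g(w_l)$ is isomorphic to $\mathfrak g$, so the dimensions agree. Hence $\mathfrak g(w_l)\to\mathfrak g$ as spaces of vector fields, and the brackets converge.

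The isotropy algebras converge to $\mathfrak k$, and their Killing complements converge to $\mathfrak m$. Any limit of the nilradicals is a nilpotent ideal of dimension $\dim\mathfrak n$, so it equals $\mathfrak n$. Consequently, whenever $t_l/\tau_l\to1$, there are $F_l\in\mathrm{GL}(\mathfrak g)$ preserving $\mathfrak k$, $\mathfrak m$ and $\mathfrak n$ such that
$$F_l^{-1}[F_l\,\cdot,F_l\,\cdot]\to[\cdot,\cdot],\qquad t_l^{-1}F_l^*(g,H)(t_l)\to(g,H)(1).\tag{11}$$
Here the gauge automorphisms have been absorbed into $F_l$.

We claim that $|\det F_l|_{\mathfrak m/\mathfrak n}|$ is bounded above. Write $\mathfrak g/\mathfrak n=\mathfrak s\oplus\mathfrak z$, with $\mathfrak s$ semisimple and $\mathfrak z$ central. Let $\chi_j(X)$ be the traces of $\operatorname{ad}X$ on the composition factors of the $\mathfrak g$-module $\mathfrak g\otimes\mathbb C$. The $\chi_j$ descend to $\mathfrak g/\mathfrak n$ and vanish on $\mathfrak s$. They have no common kernel on $\mathfrak z$, because the radical acts by scalars on each factor and its ad-nilpotent elements lie in $\mathfrak n$. Thus
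$$\Psi(X)=\operatorname{tr}_{\mathfrak g/\mathfrak n}(\operatorname{ad}X)^2+\sum_j|\chi_j(X)|^2$$
is a nondegenerate quadratic form on $\mathfrak g/\mathfrak n$.

Now $|\Psi(X)|$ is at most a constant times the squared spectral radius of $\operatorname{ad}X$. By (11), the forms $F_l^*\Psi$ are bounded, so $|\det F_l|_{\mathfrak g/\mathfrak n}|$ is bounded. Also $F_l^*B\to B$, and $B$ is definite on $\mathfrak k$, so $|\det F_l|_{\mathfrak k}|\to1$. This proves the claim.

Take $t_l=\tau_l$. The logarithm of the determinant of the quotient metric on $\mathfrak m/\mathfrak n$ has derivative $-2\operatorname{tr}_{\mathfrak r}P$. So the claim and (11) give
$$-2\int_1^{\tau_l}\operatorname{tr}_{\mathfrak r}P\ge\dim\mathfrak r\,\log\tau_l-C .$$
By (11), $\tau_l|\varphi(\tau_l)|^2$ and $\tau_lS^*(\tau_l)$ are bounded. We have $\langle\mathcal R,\hat\beta\rangle=\langle\mathcal R_W,\beta\rangle-\operatorname{tr}_{\mathfrak r}P$. Lemma 4.1(c) now shows that $\mathcal F(\tau_l)$ is bounded above.

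Thus $\mathcal F'\ge0$ is integrable on $[1,\infty)$. We can therefore choose $t_l$ with $t_l/\tau_l\to1$ and $t_l\mathcal F'(t_l)\to0$. By (11), in suitable orthonormal frames, $t_l\mathcal R(t_l)\to\mathcal R(1)$ and $\sqrt{t_l}\,\Phi(t_l)\to\Phi(1)$.

The matrices $\beta(t_l)$ have fixed eigenvalues, so they subconverge. By (8), the limit satisfies the first equation of (10). The coefficients in (9) range over a fixed finite set and every term is nonnegative. So $t_l\Delta(t_l)\to0$ gives the second equation. ∎

In the rest of this section $t=1$ and (10) holds. Let $e_i$ be an orthonormal basis of $\mathfrak r$. Put $\theta_i=\theta_{e_i}$ and $\vartheta(X)=\operatorname{ad}X|_{\mathfrak n}$.

**Lemma 5.2.** *Condition (M2) holds with $\mathfrak u=\mathfrak k\oplus\mathfrak r$. Moreover,*
$$\sum_i[\vartheta(e_i),\vartheta(e_i)^t]=0,\qquad\theta_i^t\cdot\varphi=0 .\tag{12}$$

*Proof.* By (10), the components of $\Phi$ of types $(\mathfrak r,\mathfrak r,W)$ and $(\mathfrak r,\mathfrak r,\mathfrak r)$ vanish, and each $\theta_i$ commutes with $\beta$. So $H(\mathfrak r,\mathfrak r,\cdot)=0$, and $\mathfrak u$ is a subalgebra. It is isomorphic to the reductive algebra $\mathfrak g/\mathfrak n$.

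Put $\Theta=\sum_i[\theta_i,\theta_i^t]$. The $W$-block of (6) reads
$$\tfrac12\beta=\mathsf m(\varphi)+\tfrac12\Theta.$$
Pair this with $\Theta$. The left side gives zero, since $\beta$ commutes with each $\theta_i$. By (2),
$$0=\tfrac1{12}\sum_i|\theta_i^t\cdot\varphi|^2+\tfrac12|\Theta|^2 .$$
So both terms vanish.

Let $\Pi$ be the orthogonal projection onto a subspace invariant under all $\theta_i$. Then $0=\operatorname{tr}\Pi\Theta$ is the sum of the squared Hilbert–Schmidt norms of the operators $\Pi\theta_i(1-\Pi)$. Hence the orthogonal complement is also invariant.

Apply this to $\mathfrak n^*$. It follows that each $\theta_i$ preserves $\mathfrak n$, which means $H(\mathfrak r,\mathfrak n,\mathfrak n)=0$. Therefore $\iota_YH=0$ for $Y\in\mathfrak u$, and (12) holds. Since $\mathfrak k$ acts by skew maps, the same argument shows that $\mathfrak u$ acts completely reducibly on $\mathfrak n$, and hence on $\mathfrak g$.

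Finally, the ungauged flow satisfies $g-\partial_tg=g+2P+\mathcal L_Ug$. The invariant field $U$ commutes with each $Y\in\mathfrak g$, so $(\mathcal L_Ug)(Y,Y)=U(|Y|^2)$. Thus $q=g+2P$. By (10), this form is positive semidefinite on $\mathfrak m$ with kernel $\mathfrak r$. ∎

Let $\operatorname{Ric}_{\mathfrak u}$ be the form (4) for the unimodular algebra $\mathfrak u=\mathfrak k\oplus\mathfrak r$. The $\mathfrak r$-block of (10) now reads
$$\operatorname{Ric}_{\mathfrak u}(X,X)-\operatorname{tr}\big(\operatorname{Sym}\vartheta(X)\big)^2=-\tfrac12|X|^2\qquad(X\in\mathfrak r).\tag{13}$$

**Lemma 5.3.** *Condition (M1) holds.*

*Proof.* We build a torsion-free Einstein space from $(\mathfrak u,\mathfrak k)$, in the spirit of [LL]. Let $k=\dim\mathfrak n$ and $\chi=\operatorname{tr}\vartheta$. On the Euclidean space $V=\mathfrak n\oplus\mathbb R^2$, define a representation of $\mathfrak u$ by
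$$\vartheta'=\Big(\vartheta-\frac\chi k\operatorname{Id}\Big)\oplus\frac1{\sqrt{2k}}\operatorname{diag}(\chi,-\chi).$$
If $k=0$, put $\vartheta'=0$. This representation is trace-free and is skew on $\mathfrak k$. It satisfies the first equation of (12), and $\operatorname{tr}(\operatorname{Sym}\vartheta')^2=\operatorname{tr}(\operatorname{Sym}\vartheta)^2$.

Form the Lie algebra $\mathfrak g'=(\mathfrak u\oplus\mathbb RZ)\ltimes V$. Here $V$ is abelian, $[Z,\mathfrak u]=0$, and $Z$ acts on $V$ by the scalar $(2\dim V)^{-1/2}$. Give $\mathfrak m'=\mathfrak r\oplus\mathbb RZ\oplus V$ the orthogonal sum metric with $|Z|=1$.

By (4), (12) and (13), the operator $\operatorname{Ric}^*$ equals $-\frac12$ on $\mathfrak r\oplus\mathbb RZ$ and $0$ on $V$. The mean curvature vector acts by $0$ on $\mathfrak r\oplus\mathbb RZ$ and by $\frac12$ on $V$. So this locally homogeneous metric has $\operatorname{Ric}=-\frac12g$.

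Let $G_{\mathfrak u}\subset G'$ be the simply connected groups of $\mathfrak u\subset\mathfrak g'$. Let $K\subset G_{\mathfrak u}$ be the connected subgroup with Lie algebra $\mathfrak k$. We show that $K$ is closed (compare [Spi]).

The closure $\bar K$ preserves $\mathfrak k$, $\mathfrak m'$ and the metric. If $\bar K\ne K$, its Lie algebra contains some $0\ne X\in\mathfrak m'$. Then $[X,\mathfrak k]\subset\mathfrak k\cap\mathfrak m'=0$, and $\operatorname{ad}X$ is skew on $\mathfrak m'$. So $X$ defines an invariant local Killing field, which has constant length. Bochner's formula gives $\operatorname{Ric}(X,X)\ge0$, a contradiction.

Thus $G'/K\cong G_{\mathfrak u}/K\times\mathbb R\times V$ is a homogeneous Einstein manifold with negative scalar curvature. By (R1), $G_{\mathfrak u}/K$ is contractible. Let $N$ be the simply connected group of $\mathfrak n$. Then
$$\Sigma=(G_{\mathfrak u}\ltimes N)/K\cong G_{\mathfrak u}/K\times N$$
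is contractible. The $\mathfrak k$-invariant tensors that define $w$ extend to invariant tensors on $\Sigma$. ∎

This proves Proposition 2.2, and completes the proofs of Theorems A and B and Corollary D.

## 6. Proof of Theorem C

On an expanding soliton, $S(t)=S(1)/t$ is nondecreasing, so $S\le0$. By Theorem B, $M$ is diffeomorphic to $\mathbb R^n$. The bounds of Lemma 2.1 hold for all $t>0$ by self-similarity. Every rescaling of the flow is isomorphic to the flow itself, so $w=z_0$ is recurrent. Hence (10), (12) and (13) hold at $t=1$.

*Harmonicity.* By (6), the $\Lambda^3\mathfrak m^*$-component of $2\mathcal R\cdot\Phi=-\Phi$ is
$$2P\cdot H-d\eta=-H.$$
So along (5), at $t=1$,
$$(|H|^2)'=\langle2P\cdot H,H\rangle-2\langle d\eta,H\rangle=-|H|^2-3|\eta|^2 .$$
On a soliton $t|H|^2$ is constant, so $\eta=0$. Since $U\in\mathfrak r$, Lemma 5.2 gives $\iota_UH=0$. Therefore $d^*H=0$.

*The derivation.* We now have $\hat\beta=\operatorname{diag}(2P,-2P)$. Let $D_0$ be $0$ on $\mathfrak u$ and $P+\frac12$ on $\mathfrak n$. By (10) and $\mathfrak k$-invariance, $D_0$ is a symmetric derivation of $\mathfrak g$ with $D_0\cdot H=H$. Moreover,
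$$g^{-1}(\operatorname{Ric}-\tfrac14H^2)=-\tfrac12+D_0-\operatorname{Sym}(\operatorname{ad}U).$$
It remains to show that $\operatorname{Sym}(\operatorname{ad}U)$, extended by zero on $\mathfrak k$, is a derivation that annihilates $H$.

Let $Z$ be central in $\mathfrak u$. The first equation of (12) gives
$$\sum_i|[\vartheta(e_i),\vartheta(Z)^t]|^2=\sum_i|[\vartheta(e_i),\vartheta(Z)]|^2=0.$$
Since $\vartheta(\mathfrak k)$ is skew, $\operatorname{Sym}\vartheta(Z)$ commutes with all of $\vartheta(\mathfrak u)$. In particular it is trace-orthogonal to $\vartheta([\mathfrak u,\mathfrak u])$.

Let $Z'$ be the $\mathfrak r$-component of $Z$, and let $\mathfrak r_1$ be the image of $[\mathfrak u,\mathfrak u]$ in $\mathfrak r$. Let $X$ be the orthogonal projection of $Z'$ onto $\mathfrak r_1$. The map $\operatorname{ad}Z'$ vanishes on $\mathfrak k$ and is skew on $\mathfrak r$. So the first and third terms of the polarization of (4) cancel in $\operatorname{Ric}_{\mathfrak u}(Z',X)$. With (13), this gives
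$$-\tfrac12|X|^2=\operatorname{Ric}_{\mathfrak u}(Z',X)=\tfrac14\sum_{i,j}g(\mu(e_i,e_j),X)^2 .$$
Hence $X=0$. Thus the image of the centre of $\mathfrak u$ in $\mathfrak r$ is the orthogonal complement of $\mathfrak r_1$.

Since $U\perp\mathfrak r_1$, we have $U=Z'$ for some central $Z$. Then $\operatorname{Sym}(\operatorname{ad}U)$ is $0$ on $\mathfrak u$ and equals $\operatorname{Sym}\vartheta(Z)$ on $\mathfrak n$. It commutes with $\vartheta(\mathfrak u)$. By the second equation of (12), it is a derivation of $\mathfrak n$ that annihilates $H$. So it is a derivation of $\mathfrak g$, and $D=D_0-\operatorname{Sym}(\operatorname{ad}U)$ has the required properties. ∎
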